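\documentclass[a4paper,12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{{}^{\infty}_{\hspace{1mm}\lambda}\mathcal{H}_{\mu}^1}

\begin{document}

\title{Kac's existence theorem for quivers with relations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For any finite quiver with finitely many relations over an algebraically closed field we prove that every positive root $d$ of the Tits form $q$ is the dimension vector of an indecomposable module. For an imaginary root there are infinitely many such modules, and in characteristic zero they depend on at least $1-q(d)$ parameters. Nothing is assumed about the representation type or the global dimension.
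\end{abstract}

\section{The result}\label{s1}

Let $\Bbbk$ be an algebraically closed field and $Q=(Q_0,Q_1)$ a finite quiver. A {\em relation} from $i$ to $j$ is a linear combination of paths of length at least two from $i$ to $j$. Fix a finite list of relations, not necessarily minimal, and let $A$ be the corresponding quotient of $\Bbbk Q$. Up to Morita equivalence, all finite-dimensional algebras arise in this way. All modules will be finite-dimensional.

If there are $a_{ij}$ arrows and $r_{ij}$ relations from $i$ to $j$, the {\em Tits form} of $A$ is
\begin{displaymath}
q(d)=\sum_i d_i^2-\sum_{i,j}a_{ij}d_id_j+\sum_{i,j}r_{ij}d_id_j .
\end{displaymath}
Put $(c,d)=q(c+d)-q(c)-q(d)$. We order vectors componentwise and denote the coordinate vectors by $e_i$. Call a vertex $i$ {\em real} if $a_{ii}=r_{ii}=0$. If $Q$ has no oriented cycles, all vertices are real. For a real vertex the reflection $\sigma_i(d)=d-(d,e_i)e_i$ preserves both $q(d)$ and the greatest common divisor $\gcd(d)$ of the coordinates.

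A nonzero $d\in\mathbb{N}^{Q_0}$ is {\em fundamental} if $q(d)\le0$ and $(c,d-c)<0$ for every integral $c$ with $0<c<d$ which is not proportional to $d$. The {\em positive roots} form the smallest set which contains the fundamental vectors and the $e_i$ for real $i$, and which contains $\sigma_i(d)$ whenever it contains $d$, the vertex $i$ is real and $(d,e_i)<0$. A root $d$ is {\em imaginary} if $q(d)\le 0$. Otherwise $q(d)=1$.

Let $\mathrm{mod}(d)$ be the variety of $A$-modules of dimension vector $d$, with the action of $G_d=\prod_i\mathrm{GL}_{d_i}$. Let $\mathrm{ind}(d,e)$ be its constructible subset of indecomposable modules with $e$-dimensional endomorphism algebra. The {\em number of parameters} of the indecomposable modules is
\begin{displaymath}
\pi(d)=\max_e\big(\dim\mathrm{ind}(d,e)-\dim G_d+e\big).
\end{displaymath}
Thus $\pi(d)=-\infty$ if there are none, and $\pi(d)\ge1$ exactly when there are infinitely many isomorphism classes. We prove the following.

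\begin{theorem}\label{tmain}
Let $d$ be a positive root of the Tits form of $A$.
\begin{enumerate}[(1)]
\item There is an indecomposable $A$-module of dimension vector $d$.
\item If $d$ is imaginary, there are infinitely many, up to isomorphism.
\item\label{tm3} If $\gcd(d)$ is nonzero in $\Bbbk$, then $\pi(d)\ge 1-q(d)$.
\end{enumerate}
\end{theorem}

As soon as $q$ takes a negative value on a positive vector, the following consequence applies to a suitable set of vertices.

\begin{corollary}\label{chyp}
Let $J\subset Q_0$ be minimal among the sets which support a non-negative vector with $q<0$, and assume that the vertices in $J$ are real. Then every $d\in\mathbb{N}^J$ with $q(d)<0$ is a positive root. In particular, if $\mathrm{char}\,\Bbbk=0$, then $\pi(d)\ge1-q(d)$ for all such $d$.
\end{corollary}

If there are no relations, our roots are the usual ones, and Theorem~\ref{tmain} is part of Kac's theorem \cite{Ka}. With relations, the closest earlier result is that of Bongartz \cite{Bo}. It matches the indecomposables with the positive solutions of $q(d)=1$ when $A$ has a preprojective component and $q$ is weakly positive. The Tits form of a tame algebra is weakly non-negative \cite{Pe}, and the converse holds for strongly simply connected algebras \cite{BPS}. Kac's theorem has also been extended to other hereditary categories, see \cite{CB}.

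For a general algebra, a negative value of $q$ is normally used only to detect wildness. This is how Drozd and Mazorchuk use it in their study of Harish-Chandra bimodules \cite[Section~3]{DM}. The dimension count behind that test produces many modules of dimension vector $d$, but all of them might be decomposable. Theorem~\ref{tmain} produces indecomposable ones.

Only the existence half of Kac's theorem survives. For the arrows $a:1\to2$, $b:2\to3$, $c:1\to3$ with $ba=0$, there is an indecomposable string module of dimension vector $(1,2,1)$, and $q(1,2,1)=2$. Nor can one define fundamental vectors, as for quivers, by connected support and $(d,e_i)\le0$. Take $1\rightrightarrows2\to3\to4\rightrightarrows5$ with the path from $2$ to $4$ as the relation. The vector $(1,1,1,1,1)$ is orthogonal to all $e_i$, but all modules of this dimension vector decompose. We do not know whether the hypothesis in \eqref{tm3} can be dropped.

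The proof of Theorem~\ref{tmain} is given in Section~\ref{s3}. It rests on a monotonicity statement along root strings, which replaces Weyl group invariance and occupies Section~\ref{s2}. Like Kac, we pass to finite fields and count orbits on Grassmannians. We compare them by a Radon transform; for its use in counting orbits see \cite{Kan,St}. Two further known devices make the transform respect absolute indecomposability. One is reduction modulo a divisor of $|\FF|-1$, familiar from Hall algebras \cite{Ri}. The other is a twist by a generic character, as in \cite{HLR}. In Section~\ref{s4} we return to Harish-Chandra bimodules.

\section{Root strings of indecomposable modules}\label{s2}

Write $[X,Y]=\dim\Hom_A(X,Y)$ and $[X,Y]^1=\dim\Ext^1_A(X,Y)$. A number is {\em between} $a$ and $b$ if it lies in the closed interval with these ends, taken in either order. This section is devoted to the following statement.

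\begin{theorem}\label{tstr}
Let $i$ be a real vertex, let $d\ne e_i$ be the dimension vector of an indecomposable module, and let $j$ be an integer between $0$ and $-(d,e_i)$. Assume that $j\ge0$, or that no relation starts or ends at $i$. Put $d'=d+je_i$.
\begin{enumerate}[(i)]
\item\label{ts1} We have $\pi(d')\ge\min\{1,\pi(d)\}$.
\item\label{ts2} If $\gcd(d')$ is nonzero in $\Bbbk$, then $\pi(d')\ge\pi(d)$.
\end{enumerate}
\end{theorem}

We first recall two standard facts, valid over any field. The vertices, arrows and relations give the first three terms of a projective resolution of any module $X$, see \cite{BK}. Hence there is a complex
\begin{displaymath}
\bigoplus_{i}\Hom(X_i,Y_i)\longrightarrow
\bigoplus_{i,j}\Hom(X_i,Y_j)^{a_{ij}}\longrightarrow
\bigoplus_{i,j}\Hom(X_i,Y_j)^{r_{ij}}
\end{displaymath}
with $H^0=\Hom_A(X,Y)$ and $H^1=\Ext_A^1(X,Y)$, and $\Ext_A^2(X,Y)$ is a subquotient of its last term. If $X$ and $Y$ have dimension vectors $x$ and $y$, this gives
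\begin{equation}\label{euler}
[X,Y]^1+[Y,X]^1-[X,Y]-[Y,X]\ge-(x,y).
\end{equation}
For the simple module $S$ at a real vertex $i$ it gives $\Ext^1_A(S,S)=\Ext^2_A(S,S)=0$. If no relation starts or ends at $i$, then \eqref{euler} is an equality for $Y=S$.

Secondly, write $T\preceq T'$ if $[T,N]\le[T',N]$ and $[N,T]\le[N,T']$ for all $N$. For an exact sequence $0\to X\to E\to Y\to0$ we have $E\preceq X\oplus Y$. If it does not split, then $[Y,E]<[Y,X\oplus Y]$, and therefore
\begin{equation}\label{drop}
[E,E]\le[X\oplus Y,E]<[X\oplus Y,X\oplus Y].
\end{equation}

The proof of Theorem~\ref{tstr} needs five lemmas. In the first three, $A$ is taken over a finite field $\FF$ of characteristic $p$ with $\nu$ elements. We fix an integer $B\ge1$, a prime $\ell>B$ different from $p$, and an algebraically closed field $\Lambda$ of characteristic $\ell$. We assume that
\begin{equation}\label{adm}
\text{$\nu-1$ is divisible by $\ell$ and by every positive integer $n\le B$ prime to $p$.}
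\end{equation}

\begin{lemma}\label{lradon}
Let $M$ be an $\FF$-space of dimension $m\le B$. For $0\le h\le m$ let $V_h$ be the space of $\Lambda$-valued functions on the $h$-dimensional subspaces of $M$. For $k$ between $h$ and $m-h$ define $R:V_h\to V_k$ by $Rf(K)=\sum_H f(H)$, where the sum is over all $H$ incident to $K$, that is, $H\subset K$ or $K\subset H$. Then $R$ is injective.
\end{lemma}

\begin{proof}
Passing to annihilators in $M^*$ if necessary, we assume $h\le k\le m-h$. Let $U:V_n\to V_{n+1}$ and $D:V_n\to V_{n-1}$ be given by summation over incident subspaces. Two distinct $n$-dimensional subspaces span an $(n+1)$-dimensional one exactly when their intersection has dimension $n-1$. Since $\nu=1$ in $\Lambda$, the number of lines in an $s$-dimensional space equals $s$ in $\Lambda$. Therefore
\begin{equation}\label{sl2}
DU-UD=m-2n\quad\text{on }V_n,
\end{equation}
and $U^a=a!\,R$ on $V_h$, where $a=k-h$.

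Suppose that $f\ne0$ and $Rf=0$. Take $s$ maximal with $g=D^sf\ne0$. By \eqref{sl2}, the operator $DU^{n+1}-U^{n+1}D$ is a multiple of $U^n$ on each $V_l$. So $U^nf'=0$ implies $U^{n+1}Df'=0$ for $f'\in V_l$, and we get $U^{a+s}g=0$. On the other hand, $Dg=0$ and \eqref{sl2} give
\begin{displaymath}
DU^ng=n(w-n+1)U^{n-1}g,\qquad w=m-2(h-s).
\end{displaymath}
As $a+s\le w\le m<\ell$, these coefficients are nonzero for $1\le n\le a+s$. Hence $U^{a+s}g\neq0$, a contradiction.
\end{proof}

Call a finite-dimensional $\FF$-algebra {\em good} if it is local and the degree of its residue field over $\FF$ is a power of $p$, possibly $1$. Call a module good if its endomorphism algebra is good. Absolutely indecomposable modules are good.

\begin{lemma}\label{lorb}
Let $F\ne0$ be an $A$-module and $M$ an $\End_A(F)$-module, with $\dim F\le B$ and $m=\dim M\le B$. For an $\FF$-subspace $K\subset M$ put
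\begin{displaymath}
E_K=\{\varphi\in\End_A(F)\mid\varphi K\subset K\}.
\end{displaymath}
Let $o_h$ be the number of $\Aut_A(F)$-orbits of $h$-dimensional subspaces $K$ for which $E_K$ is good. Then $o_k\ge o_h$ for every $k$ between $h$ and $m-h$.
\end{lemma}

\begin{proof}
Let $f_i=\dim F_i$ and $n=\gcd(f_i)$, and let $n'$ be the part of $n$ prime to $p$. Choose integers $c_i$ with $\sum c_if_i=n$. By \eqref{adm} and $n'<\ell$, there is a character $\chi_0:\FF^\times\to\Lambda^\times$ of order $n'$. Define a character of $\Aut_A(F)$ by
\begin{displaymath}
\chi(g)=\chi_0\Big(\prod_i\det(g|_{F_i})^{c_i}\Big).
\end{displaymath}
The stabilizer of $K$ is $E_K^\times$. Suppose that $E_K$ is local, with residue field $\FF'$ of degree $r$. As an $E_K$-module, $F_i$ has $f_i/r$ composition factors, all isomorphic to $\FF'$. So $r$ divides $n$, and $\chi(g)=\chi_0(N\bar g)^{n/r}$ for $g\in E_K^\times$, where $N\bar g$ is the norm of the residue class of $g$. The norm is surjective. Hence $\chi$ is trivial on $E_K^\times$ if and only if $n'$ divides $n/r$, that is, if and only if $E_K$ is good.

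Let $W_h\subset V_h$ consist of the functions $f$ which satisfy $f(gH)=\chi(g)f(H)$ for all $g$ and vanish at all $H$ with non-local $E_H$. We have just shown that $\dim W_h=o_h$. By Lemma~\ref{lradon}, it suffices to check that $R(W_h)\subset W_k$.

The map $R$ is equivariant, so only the support has to be checked. Let $f\in W_h$, and let $E_K$ be non-local. Choose an idempotent $\varepsilon\ne0,1$ in $E_K$ and an element $\zeta\in\FF^\times$ of order $\ell$. Then $g=\zeta\varepsilon+(1-\varepsilon)$ has order $\ell$. Since $\Lambda$ has characteristic $\ell$, we have $\chi(g)=1$. Thus $g$ permutes the subspaces $H$ incident to $K$ and preserves $f$. An orbit of length $\ell$ contributes zero to $Rf(K)$. A fixed $H$ is stable under $\varepsilon=(g-1)/(\zeta-1)$, so $E_H$ is non-local and $f(H)=0$. Therefore $Rf(K)=0$.
\end{proof}

\begin{lemma}\label{lcount}
Let $i$, $d$, $j$ and $d'$ satisfy the conditions of Theorem~\ref{tstr}, and take $B=(|Q_1|+1)(\sum_l d_l+|j|)$. Let $N(c)$ be the number of isomorphism classes of good modules of dimension vector $c$. Then $N(d')\ge N(d)/(2B+1)^2$.
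\end{lemma}

\begin{proof}
Let $S$ be the simple module at $i$, and put
\begin{displaymath}
u(X)=[S,X]^1-[X,S],\qquad v(X)=[X,S]^1-[S,X].
\end{displaymath}
Let $X$ have no direct summand $S$, and let $F\subset X$ be the intersection of the kernels of all maps $X\to S$. Then $X/F$ is a sum of copies of $S$. Since $\Ext^1_A(S,S)=0$, every map $F\to S$ extends to $X$, so $[F,S]=0$. The connecting map
\begin{displaymath}
\Hom_A(S,X/F)\longrightarrow M=\Ext^1_A(S,F)
\end{displaymath}
is injective, because a nonzero element of its kernel would split off a copy of $S$. Its image is a subspace $K\subset M$.

Conversely, a module $F$ with $[F,S]=0$ and a subspace $K\subset M$ define an extension
\begin{displaymath}
0\longrightarrow F\longrightarrow X_K\longrightarrow K\otimes S\longrightarrow0
\end{displaymath}
whose connecting map is the inclusion. The module $X_K$ has no summand $S$, and the previous construction recovers $F$ and $K$ from it. Every map $X_K\to X_{K'}$ preserves $F$, and $\varphi\in\End_A(F)$ extends to such a map exactly when $\varphi K\subset K'$. Thus, for fixed $F$, the isomorphism classes of the $X_K$ correspond to the $\Aut_A(F)$-orbits of subspaces.

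An endomorphism of $X_K$ which vanishes on $F$ induces zero on $K\otimes S$. So the surjection $\End_A(X_K)\to E_K$ has kernel of square zero, and $X_K$ is good if and only if $E_K$ is good. Finally, the long exact sequences and $\Ext^1_A(S,S)=\Ext^2_A(S,S)=0$ give
\begin{displaymath}
u(X_K)=\dim M-2\dim K,\qquad v(X_K)=v(F).
\end{displaymath}

Let $N(c;u,v)$ count the good modules $X\not\cong S$ of dimension vector $c$ with $u(X)=u$ and $v(X)=v$. Let $c$ lie on the segment from $d$ to $d'$. Then $\dim F$ and $\dim M\le|Q_1|\dim F$ are at most $B$. Summing Lemma~\ref{lorb} over the isomorphism classes of $F$, we obtain
\begin{displaymath}
N(c+ae_i;u-2a,v)\ge N(c;u,v)\quad\text{for $a$ between $0$ and $u$.}
\end{displaymath}
Vector space duality interchanges $u$ and $v$. The same statement for the opposite algebra therefore reads
\begin{displaymath}
N(c+be_i;u,v-2b)\ge N(c;u,v)\quad\text{for $b$ between $0$ and $v$.}
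\end{displaymath}

We may assume $N(d)>0$. Since $|u(X)|,|v(X)|\le B$ and $d\ne e_i$, there are $u,v$ with $N(d;u,v)\ge N(d)/(2B+1)^2$. By \eqref{euler}, $u+v\ge-(d,e_i)$, with equality if no relation starts or ends at $i$. Under either hypothesis of Theorem~\ref{tstr}, the integer $j$ is thus between $0$ and $u+v$. So $j=a+b$ with $a$ between $0$ and $u$, $b$ between $0$ and $v$, and $ab\ge0$. Now apply the two inequalities in turn.
\end{proof}

We return to the algebraically closed field $\Bbbk$. The next lemma is a version of Thompson's lemma on lattices \cite{Th}. Put $\mathcal{O}=\Bbbk[[t]]$ and $\mathcal{K}=\Bbbk((t))$. A {\em lattice} in an $A\otimes\mathcal{K}$-module means a full $\mathcal{O}$-lattice stable under $A$.

\begin{lemma}\label{llat}
Let $X$ be an indecomposable $A\otimes\mathcal{K}$-module with a lattice $L'$. Then $X$ has a lattice $L$ such that $L/tL$ is indecomposable and $L/tL\preceq L'/tL'$.
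\end{lemma}

\begin{proof}
Among the lattices with $L/tL\preceq L'/tL'$, choose one for which $[L/tL,L/tL]$ is minimal. Suppose that $L/tL=U\oplus V$ with $U,V\ne0$. Let $L_0=L$, and let $L_1$ be the preimage of $U$.

Assume that we have $tL_{n-1}\subset L_n\subset L_{n-1}$ with $L_n/tL_{n-1}\cong U$ and $L_{n-1}/L_n\cong V$. Then $L_n/tL_n$ has the submodule $tL_{n-1}/tL_n\cong V$ with quotient $U$. By minimality and \eqref{drop}, this submodule has a complement. Let $L_{n+1}\subset L_n$ be the preimage of the complement. This continues the construction, and
\begin{displaymath}
L_{n+1}+tL_{n-1}=L_n,\qquad L_{n+1}\cap tL_{n-1}=tL_n\qquad(n\ge1).
\end{displaymath}
Put $L_U=\bigcap_nL_n$. The first equality gives $L_n=L_{n+1}+t^nL$ by induction. By completeness, $L_U$ therefore maps onto $U$. The second equality shows, again by induction, that $x\in L$ and $tx\in L_U$ imply $x\in L_U$. Thus $L_U/tL_U=U$. In the same way we find $L_V$ with $L_V/tL_V=V$. By Nakayama's lemma $L=L_U\oplus L_V$, which contradicts the indecomposability of $X$.
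\end{proof}

\begin{lemma}\label{lmult}
If $\pi(c)\ge1$, then $\pi(rc)\ge1$ for every $r\ge1$.
\end{lemma}

\begin{proof}
For some $e$, an irreducible locally closed subset of $\mathrm{ind}(c,e)$ meets two different orbits. Join them by an irreducible curve $C$ inside this subset. All orbits in $\mathrm{ind}(c,e)$ have the same dimension and so are closed in it. Hence each of them meets $C$ in a finite set. Shrinking $C$, we assume that it is smooth. Denote the module at $z\in C$ by $X_z$.

The closure $\Gamma$ of the constructible set $\{(z,w)\mid X_z\cong X_w\}\subset C\times C$ has dimension one. Let $e'$ be the minimum of $[X_z,X_w]$ on $C\times C$. We claim that $e'<e$. Otherwise the spaces $\Hom_A(X_z,X_w)$ would form a vector bundle near the diagonal. The isomorphisms would form a non-empty open subset of its total space, and $\Gamma$ would be all of $C\times C$.

For all but finitely many $z$, the diagonal is the only component of $\Gamma$ through $(z,z)$. Fix such a $z$ and a local parameter $s\in\Bbbk(C)$ at $z$. Completing the family at $z$ gives an $A\otimes\Bbbk[[s]]$-module $L'$. Put $t=s^r+s^{r+1}$. Since $dt/ds\ne0$, the totally ramified extension $\Bbbk((s))/\mathcal{K}$ of degree $r$ is separable. Consider $L'$ as a lattice in the $A\otimes\mathcal{K}$-module $X=L'[1/t]$. Then $L'/tL'$ has a filtration with $r$ factors $X_z$, so $L'/tL'\preceq X_z^r$.

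Over an algebraic closure $\overline{\mathcal{K}}$, the module $X$ is the direct sum of the modules $X^\tau$ at the $\overline{\mathcal{K}}$-points $z_\tau$ of $C$ given by the $r$ embeddings $\tau:\Bbbk((s))\to\overline{\mathcal{K}}$ over $\mathcal{K}$. Each $X^\tau$ is indecomposable with $e$-dimensional endomorphism algebra, because this constructible property holds at all closed points of $C$. For $\tau\ne\tau'$ the point $(z_\tau,z_{\tau'})$ is off the diagonal and specializes to $(z,z)$, so it is not in $\Gamma$. Hence the $X^\tau$ are pairwise non-isomorphic. The Galois group permutes them transitively, so $X$ is indecomposable by the Krull--Schmidt theorem.

Lemma~\ref{llat} now gives an indecomposable reduction $T_z\preceq X_z^r$ of dimension vector $rc$. By semicontinuity,
\begin{displaymath}
[T_z,T_z]\ge\dim_{\mathcal{K}}\End(X)\ge re+r(r-1)e'>r^2e'.
\end{displaymath}
If $T_z\cong T_w$, then $[T_z,T_z]=[T_z,T_w]\le r^2[X_z,X_w]$, and so $[X_z,X_w]>e'$. The last inequality defines a proper closed subset of $C\times C$, which cannot contain the square of an infinite set. Therefore the $T_z$ fall into infinitely many isomorphism classes.
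\end{proof}

\begin{proof}[Proof of Theorem~\ref{tstr}]
Choose a finitely generated subring $P\subset\Bbbk$ containing the coefficients of the relations and, in case \eqref{ts2}, the inverse of $\gcd(d')$. The sets $\mathrm{ind}(d,e)$ and $\mathrm{ind}(d',e)$ are geometric fibers of constructible subsets of schemes of finite type over $P$. The dimensions of these fibers are constant on a dense open subset of $\mathrm{Spec}\,P$, see \cite[9.5.5]{EGA}. We specialize at a closed point of this subset. The specialized list of relations has the same numbers $r_{ij}$, hence the same Tits form. So we may assume that $\Bbbk=\overline{\FF}_p$.

Take $B$ as in Lemma~\ref{lcount} and a prime $\ell>B$ with $\ell\ne p$. We say that a statement holds for {\em large} $\FF$ if it holds for all finite subfields of $\Bbbk$ containing a fixed one. For large $\FF$ the relations are defined over $\FF$ and \eqref{adm} holds. The number of absolutely indecomposable modules of dimension vector $c$ over $\FF$ is
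\begin{displaymath}
N_0(c)=\sum_e|\mathrm{ind}(c,e)(\FF)|\,\frac{\nu^e-\nu^{e-1}}{|G_c(\FF)|}.
\end{displaymath}
By the Lang--Weil estimates \cite{LW}, for large $\FF$ it lies between two positive constant multiples of $\nu^{\pi(c)}$, where $\nu^{-\infty}=0$.

Suppose that, for large $\FF$, all good modules of dimension vector $d'$ are absolutely indecomposable. Then Lemma~\ref{lcount} gives $N_0(d')\ge N_0(d)/(2B+1)^2$. Since $B$ does not depend on $\FF$, we conclude that $\pi(d')\ge\pi(d)$.

Let $Y$ be a good module of dimension vector $d'$, and let $r$ be the degree of the residue field of $\End(Y)$. Over $\Bbbk$, the module $Y$ is a sum of $r$ pairwise non-isomorphic, Galois conjugate indecomposables of dimension vector $d'/r$. In case \eqref{ts2} we get $r=1$, because $r$ is a power of $p$ dividing $\gcd(d')$. This proves \eqref{ts2}.

For \eqref{ts1} we may assume $\pi(d')\le0$. By Lemma~\ref{lmult}, there are then only finitely many indecomposables whose dimension vector has the form $d'/r$. For large $\FF$ all of them are defined over $\FF$, so each is isomorphic to its conjugates. Again $r=1$, and $\pi(d')\ge\pi(d)$.
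\end{proof}

\section{Proof of Theorem~\ref{tmain}}\label{s3}

We have to show that $\pi(d)\ge\min\{1,1-q(d)\}$, and that $\pi(d)\ge1-q(d)$ if $\gcd(d)$ is nonzero in $\Bbbk$. Reflections preserve $q$ and $\gcd$. By Theorem~\ref{tstr}, both statements therefore pass from $d$ to $\sigma_i(d)$ when $(d,e_i)<0$. They are clear for $d=e_i$ with $i$ real. It remains to treat a fundamental vector $d$.

{\bf Case A.} Assume that $(c,d-c)<0$ for all integral $c$ with $0<c<d$. We use the standard argument on generic decompositions, compare \cite{Pe,CS}. The variety $\mathrm{mod}(d)$ is non-empty and is defined by $\sum r_{ij}d_id_j$ equations in an affine space of dimension $\sum a_{ij}d_id_j$. So any irreducible component $Z$ has $\dim Z\ge\dim G_d-q(d)$. Let $e$ be the minimum of $[X,X]$ on $Z$. Let $Z^\circ\subset Z$ be the dense open set of points which attain this minimum and lie on no other component.

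Suppose that a point of $Z^\circ$ has the form $X\oplus Y$ with $X,Y\ne0$. By \eqref{euler}, there is a non-split extension $E$ of one of these summands by the other. The orbit closure of $E$ is irreducible and contains $X\oplus Y$, so it lies in $Z$. But $[E,E]<e$ by \eqref{drop}, a contradiction. Hence $Z^\circ\subset\mathrm{ind}(d,e)$, and $\pi(d)\ge e-q(d)\ge1-q(d)$.

This case covers all fundamental vectors with $q(d)<0$, because $(c,d-c)=2\tau(1-\tau)q(d)$ for $c=\tau d$.

{\bf Case B.} Assume that $q(d)=0$, and write $d=r\delta$ with $\gcd(\delta)=1$. An integral $c$ with $0<c<\delta$ is not proportional to $\delta$, so $r^2(c,\delta-c)=(rc,d-rc)<0$. By Case A, $\pi(\delta)\ge1$. Lemma~\ref{lmult} gives $\pi(d)\ge1=1-q(d)$. Theorem~\ref{tmain} is proved.

\begin{proof}[Proof of Corollary~\ref{chyp}]
By minimality of $J$, a non-negative $x\in\mathbb{R}^J$ with $q(x)<0$ has no zero coordinate. We use induction on $\sum d_i$.

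Suppose that $m=(d,e_i)>0$ for some $i\in J$. For $0\le\tau\le m$ we have $q(d-\tau e_i)=q(d)-\tau(m-\tau)<0$. So the $i$-th coordinate never vanishes on this segment, and $\sigma_i(d)\in\mathbb{N}^J$. By induction $\sigma_i(d)$ is a root. Since $(\sigma_i(d),e_i)<0$, so is $d$.

Now let $(d,e_i)\le0$ for all $i\in J$. We show that $d$ is fundamental. Let $0<c<d$, with $c$ not proportional to $d$. The plane spanned by $c$ and $d$ meets $\mathbb{R}^J_{\ge0}$ in a cone with $d$ in its interior. Write $d=x+y$ with $x$ and $y$ on the two boundary rays. Both have a zero coordinate, so $q(x),q(y)\ge0$ and $(x,y)=q(d)-q(x)-q(y)<0$. We have $c=\alpha x+\beta y$ with $0\le\alpha,\beta\le1$ and $\alpha\ne\beta$. Hence
\begin{displaymath}
(c,d-c)=\alpha(1-\alpha)(d,x)+\beta(1-\beta)(d,y)+(\alpha-\beta)^2(x,y)<0.\qedhere
\end{displaymath}
\end{proof}

\section{The case of Harish-Chandra bimodules}\label{s4}

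Let $\HH$ be one of the categories of Harish-Chandra bimodules considered in \cite{DM}. As recalled in \cite[Section~3]{DM}, it is the module category of a centralizer subalgebra $\mathtt{B}$ of the basic algebra of a block of the BGG category. The Koszul grading \cite{BGS} makes $\mathtt{B}$ a positively graded $\mathbb{C}$-algebra with semisimple part of degree zero.

Graded $\mathtt{B}$-modules concentrated in a finite interval of degrees are the representations of a finite quiver with relations and without oriented cycles. Its vertices, all of them real, are the graded simple modules in these degrees. For a minimal list of relations the Tits form is, by \cite{Bo},
\begin{displaymath}
q^{\mathrm{gr}}(d)=\sum_{L,L'}\sum_{s=0}^2(-1)^s\dim\Ext^s_{\mathrm{gr}}(L,L')\,d_Ld_{L'} .
\end{displaymath}
Forgetting the grading preserves indecomposability and identifies two graded indecomposables only if they differ by a shift \cite{GG}. Theorem~\ref{tmain} thus gives the following, whatever the representation type of $\HH$.

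\begin{corollary}
Every positive root $d$ of $q^{\mathrm{gr}}$ is the vector of graded composition multiplicities of a graded lift of an indecomposable object of $\HH$. These objects depend on at least $1-q^{\mathrm{gr}}(d)$ parameters.
\end{corollary}

For example, let $\mathfrak{g}$ be simple of rank $n\ge2$, let $\lambda$ be regular and let $\mu$ be most singular. Then $\mathtt{B}$ is the coinvariant algebra. Put its $n$ generators in degree one. There are $b=\binom n2+1$ quadratic relations, and on the degrees $0,1,2$ the form is
\begin{displaymath}
q^{\mathrm{gr}}(x,y,z)=x^2+y^2+z^2-ny(x+z)+bxz.
\end{displaymath}
Let $(x,y)\in\mathbb{N}^2$ be nonzero with $x^2+y^2-nxy\le1$, that is, a root of the $n$-Kronecker quiver. Two applications of Theorem~\ref{tstr} give an indecomposable module with Hilbert function $(x,y',z)$ whenever
\begin{displaymath}
0\le z\le ny-bx\qquad\text{and}\qquad y\le y'\le n(x+z)-y.
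\end{displaymath}

Finally, consider the five-vertex fragment of a covering in Case B of \cite[Section~3]{DM}. Its Tits form is
\begin{displaymath}
x_1^2+\dots+x_5^2-(x_2+x_3)(x_1+x_4+x_5)+x_1x_4,
\end{displaymath}
and its wildness is deduced there from the value $-1$ at $(1,2,2,2,2)$. Deleting $x_1$ or $x_4$ leaves a form of type $\widetilde{A}_3$. Deleting $x_5$ leaves the positive form of the commutative square. Deleting $x_2$ or $x_3$ leaves a form of type $D_4$ plus $x_1x_4$. So Corollary~\ref{chyp} applies. Every non-negative integral vector with $q(d)<0$ is the dimension vector of a family of indecomposable representations of this fragment with at least $1-q(d)$ parameters.

\end{document}
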